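\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ld}{ld}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\CP{\mathbb{CP}}

\begin{document}

\title{Conformally K\"ahler, Einstein Surfaces and Weighted Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the conformally K\"ahler, Einstein metrics of positive scalar curvature on a compact complex orbifold surface correspond, by an explicit formula, to the weighted K\"ahler--Ricci solitons for one universal weight. Their existence is therefore equivalent to an algebraic stability condition. In the toric case, such a metric exists whenever every line through the origin leaves more than a quarter of the anti-canonical polygon on each side.
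\end{abstract}

\maketitle

\section{Introduction}

In real dimension four, K\"ahler geometry can produce Einstein metrics that are not themselves K\"ahler. Derdzi\'nski \cite{derd} found the mechanism: if a K\"ahler metric $g$ on a complex surface is Bach-flat, then it is extremal in Calabi's sense, and $s^{-2}g$ is Einstein wherever the scalar curvature $s$ is non-zero. Page's metric \cite{page} on $\CP_2\#\overline{\CP}_2$ arises in this way, as does the metric of Chen, LeBrun and Weber \cite{clw} on $\CP_2\#2\overline{\CP}_2$. LeBrun \cite{lebuniq} proved that these are the only non-K\"ahler examples on smooth compact surfaces.

The established route to such metrics has two stages. One first looks for a K\"ahler class that is a critical point of the virtual action, a function which LeBrun \cite{lebtoric} expressed in the toric case in terms of the moment polygon. One must then find an extremal metric in that class. The second stage is a fourth-order problem, and on $\CP_2\#2\overline{\CP}_2$ it was solved by a deformation argument and an analysis of bubbles \cite{clw,lebhem10}. Orbifolds support many more solutions. Derdzi\'nski \cite{derd} found examples on weighted projective planes, and Apostolov, Calderbank and Gauduchon \cite{acg} constructed infinite families of toric examples with $b_2=2$. These constructions rely on separation of variables, however, and to our knowledge there has been no general existence criterion of the kind available for K\"ahler--Einstein metrics.

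The purpose of this article is to supply one. We will see that the fourth-order problem can be bypassed altogether, because the Einstein metric is an algebraic modification of a second K\"ahler metric, which solves a complex Monge--Amp\`ere equation of a familiar type.

For $\ell\in\RR$, let $x=x(\ell)$ be the unique positive solution of
$$\ell=x^2-\frac1x,$$
and define three more positive functions of $\ell$ by
\begin{equation}\label{functions}
\sigma=\frac1{1+2x^3},\qquad A=\frac{(1+2x^3)^2}{x^2},\qquad v=\frac{x^4}{(1+2x^3)^3}.
\end{equation}
Let $\tilde g$ be a K\"ahler metric on a compact connected complex orbifold surface $(M,\tilde J)$, with K\"ahler form $\tilde\omega$ and Ricci form $\tilde\rho$. Let $\ell:M\to\RR$ be a function for which $\xi=\tilde J\nabla\ell$ is a Killing field. We call $(\tilde g,\ell)$ a {\em $v$-soliton} if
\begin{equation}\label{soliton}
\tilde\rho-i\partial\bar\partial\log v(\ell)=\tilde\omega,\qquad \int_M\ell\,v(\ell)\,d\tilde\mu=0 .
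\end{equation}
An exponential weight in place of $v$ would give the usual K\"ahler--Ricci solitons.

\begin{main}\label{A}
Let $(\tilde g,\ell)$ be a $v$-soliton on a compact complex orbifold surface $(M,\tilde J)$. Then $\lambda=1-|\xi|^2/A(\ell)$ is everywhere positive, and
\begin{equation}\label{formula}
h=\sigma\Big(\lambda\,\tilde g+\frac{1+\lambda}{\lambda A}\,\xi^\flat\otimes\xi^\flat\Big)
\end{equation}
is an Einstein metric with Ricci tensor $r=3h$. The metric $g=x^2h$ is K\"ahler, with scalar curvature $12x$, for a complex structure $J$ such that $(M,J)$ and $(M,\tilde J)$ are $\xi$-equivariantly biholomorphic. Conversely, every conformally K\"ahler, Einstein metric with $r=3h$ on a compact complex orbifold surface arises in this way from exactly one $v$-soliton.
\end{main}

We call $\xi=J\nabla x$ the {\em characteristic field} of $h$. It vanishes identically iff $h$ is itself K\"ahler. Since $\xi$ is a Killing field of $h$ with zeroes, Bochner's theorem shows that assuming positive Einstein constant excludes only K\"ahler--Einstein metrics.

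Solitons with arbitrary weights have an existence theory, due to Berman and Witt Nystr\"om \cite{bwn} and to Han and Li \cite{hanli}. We prove that their weak solutions are smooth in the orbifold sense, and so obtain a theorem of Yau--Tian--Donaldson type for these non-K\"ahler Einstein metrics. The stability condition involved is recalled in \S\ref{volume}.

\begin{main}\label{B}
Let $M$ be a compact complex orbifold surface, and let $\xi$ be a real holomorphic vector field whose flow lies in a compact torus of automorphisms. Then $\xi$ is the characteristic field of a conformally K\"ahler, Einstein metric with $r=3h$ iff $c_1(M)>0$ and $(M,\xi)$ is weighted K-stable for the weight $v$. The metric is then unique up to automorphisms preserving $\xi$.
\end{main}

In the toric case, only a problem in two real variables remains.

\begin{main}\label{C}
Let $M$ be a toric orbifold surface with $c_1>0$, let $P\subset\RR^2$ be its anti-canonical polygon, and set
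$$\mathcal V(\xi)=\frac{4\pi^2}{3}\int_P\sigma\big(\langle\xi,p\rangle\big)\,dp,\qquad \xi\in\RR^2 .$$
Every critical point $\xi$ of $\mathcal V$ is the characteristic field of a torus-invariant, conformally K\"ahler, Einstein metric with $r=3h$ and volume $\mathcal V(\xi)$. Up to automorphisms, there are no other conformally K\"ahler metrics with $r=3h$. A critical point exists whenever every line through the origin leaves more than a quarter of the area of $P$ on each side. The constant $1/4$ is sharp.
\end{main}

Theorem \ref{C} yields non-K\"ahler Einstein orbifolds with arbitrarily large $b_2$, and settles the existence question for all Gorenstein toric del Pezzo surfaces. It also gives a new proof of the Chen--LeBrun--Weber theorem, in which the only numerical input is the inequality $3/2>7/8$. Theorem \ref{B} yields a non-K\"ahler example whose isometry group is one-dimensional. We do not know whether $\mathcal V$ can have more than one critical point, so our uniqueness assertion is made for a given characteristic field.

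Several ingredients have a history. The K\"ahler form of our soliton is the form $\rho+2i\partial\bar\partial\log s$, which LeBrun \cite{lebhem} used to prove that $c_1>0$. Local reductions of the Hermitian Einstein condition to one second-order equation go back to Przanowski and Baka \cite{przan}, and Li and Liu \cite{liliu} have used an equation of Toda type to construct Poincar\'e--Einstein metrics. What is new here is the identification with the soliton equation, together with the inequality that makes it global. The toric existence theory we invoke is due to Berman and Berndtsson \cite{bb}, following Wang and Zhu \cite{wz}, and the role of $\mathcal V$ resembles that of the volume in Sasaki geometry \cite{msy}.

Theorem \ref{A} is proved by elementary means in \S\S\ref{killing}--\ref{einstein}. Theorems \ref{B} and \ref{C} are proved in \S\ref{volume} and \S\ref{toric}, and the last two sections treat examples. The regularity theorem is deferred to Appendix \ref{regularity}.

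\section{K\"ahler Surfaces with a Killing Field}\label{killing}

Our orbifolds are connected, and may be ramified along curves. Smoothness always refers to uniformizing charts. We set $d^cf=-df\circ J$, so that $dd^c=2i\partial\bar\partial$, and we let $\Delta=\dv\nabla$. A {\em Killing potential} on a K\"ahler surface is a function $\ell$ for which $\xi=J\nabla\ell$ is a Killing field. Equivalently, $\Hess\ell$ is $J$-invariant. In this case
$$\iota_\xi\omega=-d\ell,\qquad \iota_\xi\rho=\tfrac12\,d\Delta\ell .$$

Near a point where $\xi\neq0$, choose a holomorphic function $q=q_1+iq_2$ which is constant along $\xi$ and has $dq\ne0$. Following LeBrun \cite{mcp2}, we may write
\begin{equation}\label{ansatz}
g=w\,d\ell^2+w^{-1}\theta^2+R\,(dq_1^2+dq_2^2),\qquad
\omega=d\ell\wedge\theta+R\,dq_1\wedge dq_2 .
\end{equation}
Here $\theta(\xi)=1$, while $w=|\xi|^{-2}$ and $R=we^u$ are functions of $(\ell,q)$. The $(1,0)$-forms are spanned by $dq$ and $w\,d\ell+i\theta$. An expression of this type with $w>0$ is K\"ahler iff
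\begin{equation}\label{dtheta}
d\theta=R_\ell\,dq_1\wedge dq_2+(w_{q_1}dq_2-w_{q_2}dq_1)\wedge d\ell .
\end{equation}
Writing $\Delta_0=\partial_{q_1}^2+\partial_{q_2}^2$, we therefore have
\begin{equation}\label{monopole}
\Delta_0w+(we^u)_{\ell\ell}=0 .
\end{equation}
The $(2,0)$-form $(w\,d\ell+i\theta)\wedge dq$ is closed, so $\rho=-\frac12dd^cu$. Also, $\Delta\ell=u_\ell/w$.

For a real $(1,1)$-form $\alpha$, let $[\alpha]_0$ be the coefficient of $dq_1\wedge dq_2$ in the coframe $d\ell,\theta,dq_1,dq_2$. Then $\alpha$ is determined by $\iota_\xi\alpha$ and $[\alpha]_0$. If $f$ is $\xi$-invariant, \eqref{dtheta} gives
\begin{equation}\label{ddc}
\iota_\xi\,dd^cf=-d\Big(\frac{f_\ell}{w}\Big),\qquad [dd^cf]_0=\frac{f_\ell}{w}\,R_\ell+\Delta_0f .
\end{equation}

Finally, we record some identities among the functions \eqref{functions}. If we set
$$k=\frac{dx}{d\ell}=\frac{x^2}{1+2x^3},$$
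then direct computation shows that
\begin{equation}\label{identities}
A=\frac{x^2}{k^2},\qquad v=\frac kA,\qquad \frac{dk}{d\ell}=-2\ell v,\qquad \frac{d\sigma}{d\ell}=-6v .
\end{equation}

\section{Weighted Solitons}

Let $(\tilde g,\ell)$ be a $v$-soliton. Contracting \eqref{soliton} with $\xi$ shows that $v^{-1}\dv(v\nabla\ell)+2\ell$ is constant. Our normalization of $\ell$ forces this constant to vanish, so that
\begin{equation}\label{div}
\dv(v\nabla\ell)=-2\ell v .
\end{equation}
Now write $\tilde g$ in the form \eqref{ansatz}. The left-hand side of the soliton equation is $-\frac12dd^c(u+\log v)$. By \eqref{ddc} and \eqref{div}, the soliton condition is therefore equivalent, where $\xi\neq0$, to the pair of equations
\begin{align}
(u+\log v)_\ell&=-2\ell w,\label{S1}\\
\Delta_0u&=2\ell R_\ell-2R .\label{S2}
\end{align}

The following estimate is the one global ingredient in the proof of Theorem \ref{A}.

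\begin{prop}\label{bound}
Every compact $v$-soliton satisfies $|\xi|^2<A(\ell)$.
\end{prop}

\begin{proof}
Let $c$ be the maximum over $M$ of $v|\xi|^2-k$. Since $A=k/v$, we must show that $c<0$. Suppose instead that $c\geq0$, and let $Z$ be the set where the maximum is attained. Because $k>0$, the field $\xi$ has no zeroes on $Z$, so we may use \eqref{ansatz} near any point of $Z$. Set
$$B(\ell)=\frac{v}{k+c},\qquad Y=w-B .$$
Then $Y\geq0$, and $Y$ vanishes exactly on $Z$.

By \eqref{identities}, $(\log B)_\ell=(\log v)_\ell+2\ell B$. Thus \eqref{S1} gives
$$(Be^u)_\ell=-2\ell Be^u\,Y .$$
Substituting $w=Y+B$ in \eqref{monopole}, we now obtain
$$\Delta_0Y+(e^uY)_{\ell\ell}-(2\ell Be^u\,Y)_\ell=0 .$$
This is a homogeneous linear elliptic equation for $Y$ with smooth coefficients. By the strong maximum principle, a non-negative solution which vanishes at a point also vanishes nearby. Hence $Z$ is open as well as closed, and so equals $M$. But $\xi$ vanishes at a maximum of $\ell$, which is a contradiction.
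\end{proof}

\section{The Einstein Condition}\label{einstein}

We next put the Einstein equation into a similar form. The first assertion below is due to Derdzi\'nski \cite{derd}; we include the proof because we need the accompanying identities.

\begin{prop}\label{normal}
Let $h$ be a conformally K\"ahler metric with $r=3h$ on a compact complex orbifold surface. Then there is a unique way to write $h=x^{-2}g$, with $x>0$ and $g$ K\"ahler of scalar curvature $s=12x$. The function $x$ is a Killing potential, and $\ell=x^2-1/x$ satisfies
\begin{align}
\ell&=-\tfrac12\Delta x+x^{-1}|\nabla x|^2,\label{Ea}\\
\rho+dd^c\log x&=k^{-1}\omega+x^{-2}\big(|\nabla x|^2\omega-dx\wedge d^cx\big).\label{Eb}
\end{align}
Conversely, if a positive Killing potential $x$ of a K\"ahler metric $g$ satisfies \eqref{Ea} and \eqref{Eb}, then $s=12x$, and $h=x^{-2}g$ has $r=3h$.
\end{prop}

\begin{proof}
Let $g$ be K\"ahler and let $x>0$. The metric $x^{-2}g$ is Einstein iff $r_g+2x^{-1}\Hess x$ is a multiple of $g$. This happens iff $x$ is a Killing potential and
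\begin{equation}\label{withQ}
\rho+dd^c\log x=Q\,\omega+x^{-2}\big(|\nabla x|^2\omega-dx\wedge d^cx\big)
\end{equation}
for some function $Q$. Let $L$ denote the right-hand side of \eqref{Ea}. Taking the trace of \eqref{withQ}, and also contracting it with $\xi=J\nabla x$, we find that
$$Q=\frac s4-\frac Lx,\qquad dL=Q\,dx .$$
Meanwhile, the scalar curvature of $x^{-2}g$ is
$$x^2s+6x\Delta x-12|\nabla x|^2=x^2s-12xL .$$

If this scalar curvature equals $12$, then $Q=3x^{-2}+2x^{-1}L$. It follows that $(L+x^{-1})/x^2$ is a constant $c$, and that $s=12cx$. At a maximum of $x$ we have $x^2s\geq12$, so $c>0$. Replacing $(x,g)$ by $(ax,a^2g)$ for a constant $a>0$ divides $c$ by $a^3$, and this is the only freedom available. There is thus exactly one choice with $c=1$. For that choice, $L=\ell$ and $Q=1/k$.

Conversely, if $L=\ell$ and $Q=1/k$, the same formulas give $s=12x$, and show that $x^{-2}g$ has scalar curvature $12$.
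\end{proof}

Where $\xi\neq0$, write $g$ in the form \eqref{ansatz}, with $x$ as the Killing potential:
\begin{equation}\label{hatted}
g=\hat w\,dx^2+\hat w^{-1}\theta^2+\hat R\,(dq_1^2+dq_2^2),\qquad \hat R=\hat we^{\hat u}.
\end{equation}
Set $E=x^{-2}e^{\hat u}$. Then \eqref{Eb} reads
$$-\tfrac12dd^c\log E=k^{-1}\omega+E\,dq_1\wedge dq_2 .$$
By \eqref{ddc}, the pair \eqref{Ea}--\eqref{Eb} is therefore equivalent to
\begin{align}
(\log E)_x&=-2\ell\hat w,\label{E1}\\
\Delta_0\hat u&=2\ell\hat R_x-2\big(k^{-1}\hat R+E\big).\label{E2}
\end{align}

\begin{proof}[Proof of Theorem \ref{A}]
When $\xi\equiv0$, we have $\ell\equiv0$ and $h=\tilde g/3$, and both metrics are K\"ahler--Einstein. We may thus assume that $\xi\ne0$ on an open dense set, and we begin by working there.

Relate the data in \eqref{ansatz} and \eqref{hatted} by keeping $q$ and $\theta$ the same, and setting
\begin{equation}\label{dictionary}
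k\,\hat w=w-\frac1A,\qquad e^{\hat u}=k^2e^u .
\end{equation}
Using \eqref{identities}, we then have
$$E=\frac{e^u}{A}=\frac{ve^u}{k},\qquad \hat R=k\,(R-E),\qquad (\log k)_\ell=-\frac{2\ell}{A}.$$
Hence $(\log E)_\ell=(u+\log v)_\ell+2\ell/A$. Since $\partial_\ell=k\,\partial_x$, each of \eqref{S1} and \eqref{E1} is equivalent to
$$E_\ell=-2\ell\Big(w-\frac1A\Big)E=-\frac{2\ell}{A}\,(R-E).$$
When this holds,
$$\hat R_x=k^{-1}\big(k(R-E)\big)_\ell=R_\ell-E_\ell-\frac{2\ell}{A}(R-E)=R_\ell .$$
We also have $\hat w_{q_j}dx=w_{q_j}d\ell$. The K\"ahler condition \eqref{dtheta} is therefore the same for the two sets of data. Finally, $\Delta_0\hat u=\Delta_0u$ and $k^{-1}\hat R+E=R$, so \eqref{S2} is the same as \eqref{E2}.

Thus \eqref{dictionary} exchanges the two systems, provided that $w$ and $\hat w$ are both positive. If we start from an Einstein metric, then $w=k\hat w+1/A$ is positive. If we start from a soliton, then $k\hat w=\lambda w$ is positive by Proposition \ref{bound}.

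We next check that the new structures extend over the zeroes of $\xi$. In terms of the soliton,
\begin{equation}\label{global}
g=k\Big(\lambda\tilde g+\frac{1+\lambda}{\lambda A}\,\xi^\flat\otimes\xi^\flat\Big),\qquad
\omega=k\Big(\lambda\tilde\omega+\frac1A\,d\ell\wedge\xi^\flat\Big).
\end{equation}
In the other direction, $\lambda^{-1}=1+\sigma|\xi|_g^2$, and
$$\tilde g=k^{-1}\Big(\lambda^{-1}g-\sigma(1+\lambda)\,d^cx\otimes d^cx\Big),\qquad \tilde\omega=\rho+dd^c\log x .$$
All of these tensors are smooth on $M$. The metrics are also positive-definite at the zeroes of $\xi$, where $\lambda=1$. The K\"ahler, soliton and Einstein conditions therefore hold everywhere by continuity. Since $k=x^2\sigma$, equation \eqref{global} gives \eqref{formula}. The two constructions are inverse to each other, and the uniqueness in Proposition \ref{normal} shows that $(h,J)$ determines the soliton.

It remains to compare the complex structures. Let $\phi_t$ be the flow of $\tilde\nabla\ell=-\tilde J\xi$, which preserves $\tilde J$. Let $t(\ell)=-\int_0^\ell A^{-1}d\ell$, and define
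$$\Phi(z)=\phi_{t(\ell(z))}(z).$$
Then $d\Phi=d\phi_t\circ S$, where $S=I-A^{-1}\tilde\nabla\ell\otimes d\ell$ has determinant $\lambda>0$. Moreover,
$$S^*dq=dq,\qquad S^*(w\,d\ell+i\theta)=\Big(w-\frac1A\Big)d\ell+i\theta=\hat w\,dx+i\theta .$$
So $\Phi:(M,J)\to(M,\tilde J)$ is a local biholomorphism. Multiplying $t(\ell)$ by a constant in $[0,1]$ joins $\Phi$ to the identity through local diffeomorphisms, so $\Phi$ is bijective. By construction, it commutes with all holomorphic isometries of the soliton that preserve $\ell$, and in particular with the flow of $\xi$.
\end{proof}

The K\"ahler class of $g$ can be read off from \eqref{global}. If $C$ is a $\xi$-invariant holomorphic curve, then $d\ell\wedge\xi^\flat$ restricts to $|\xi|^2\tilde\omega$ on $C$, and so
\begin{equation}\label{areas}
\int_C\omega=\int_Ck(\ell)\,\tilde\omega .
\end{equation}

\section{The Volume Function}\label{volume}

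Equation \eqref{soliton} implies that $[\tilde\omega]=2\pi c_1$, so we now assume that $c_1(M)>0$. The underlying variety of $M$, together with its ramification divisor, is then a log Fano pair.

Fix a maximal torus $\mathbf T$ of automorphisms, with Lie algebra $\mathfrak t$. Choose a $\mathbf T$-invariant K\"ahler form $\omega_0\in2\pi c_1$, and a volume form $\Omega$ whose Ricci form is $\omega_0$. Normalize the moment map $p:M\to\mathfrak t^*$ by $\int p\,\Omega=0$. The push-forward of the volume measure $d\mu_0$ under $p$ does not depend on $\omega_0$. The same is therefore true of the function
$$\mathcal V(\xi)=\frac13\int_M\sigma\big(\langle\xi,p\rangle\big)\,d\mu_0,\qquad\xi\in\mathfrak t .$$
By \eqref{identities}, its differential
\begin{equation}\label{futaki}
d\mathcal V(\xi)=-2\int_Mp\;v\big(\langle\xi,p\rangle\big)\,d\mu_0
\end{equation}
is a multiple of the weighted Futaki invariant.

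Given $\xi\in\mathfrak t$ and a $\xi$-invariant function $\varphi$, set
$$\omega_\varphi=\omega_0+dd^c\varphi,\qquad \ell_\varphi=\langle\xi,p\rangle+d^c\varphi(\xi).$$
The $v$-solitons with Killing field $\xi$ are exactly the K\"ahler solutions of
\begin{equation}\label{MA}
v(\ell_\varphi)\,\omega_\varphi^2=e^{-2\varphi}\,\Omega .
\end{equation}

\begin{prop}\label{vol}
A conformally K\"ahler, Einstein metric with $r=3h$ and characteristic field $\xi\in\mathfrak t$ has volume $\mathcal V(\xi)$.
\end{prop}

\begin{proof}
By \eqref{formula}, $d\mu_h=\sigma^2(1-|\xi|^2/A)\,d\tilde\mu$. The function $f=-1/(3x^3)$ satisfies $vf_\ell=\sigma^2/A$. Multiplying \eqref{div} by $f$ and integrating by parts therefore gives
$$\int_M\frac{\sigma^2|\xi|^2}{A}\,d\tilde\mu=-\frac23\int_M\frac{\ell v}{x^3}\,d\tilde\mu .$$
The claim now follows from the identity $\sigma^2+\frac23\ell vx^{-3}=\frac13\sigma-\frac43\ell v$, since $\ell v$ has integral zero.
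\end{proof}

We now recall the stability condition of Han and Li \cite{hanli}, in its valuative form. Let $\nu$ be a $\mathbf T$-invariant valuation, and let $\ld(\nu)$ be its log discrepancy for our pair. For sufficiently divisible $m$, choose a basis $\{e_j\}$ of $H^0(K_M^{-m})$ which consists of eigensections, with weights $\alpha_j\in\mathfrak t^*$, and which is adapted to the filtration defined by $\nu$. Set
$$S_v(\nu)=\lim_{m\to\infty}\frac{\sum_jv(\langle\xi,\alpha_j\rangle/m)\;\nu(e_j)/m}{\sum_jv(\langle\xi,\alpha_j\rangle/m)} .$$
A {\em twist} of $\nu$ is obtained by fixing $\zeta\in\mathfrak t$, and adding $\langle\zeta,\alpha\rangle$ to the value of $\nu$ on every rational function of weight $\alpha$. We say that $(M,\xi)$ is {\em weighted K-stable} if
\begin{itemize}
\item[(i)] $d\mathcal V(\xi)=0$; and
\item[(ii)] for some $\delta>1$, every $\mathbf T$-invariant divisorial valuation has a twist $\nu$ with $\ld(\nu)\geq\delta\,S_v(\nu)$.
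\end{itemize}
This is uniform stability relative to the maximal torus. For its relationship with weighted K-polystability, which we will not need, see \cite{blxz}.

By a {\em weak solution} of \eqref{MA}, we mean a bounded, $\xi$-invariant, $\omega_0$-plurisubharmonic function which is a smooth K\"ahler solution outside a proper $\xi$-invariant analytic subset. We will use the following result, which holds for any smooth positive weight. The uniqueness statement goes back to \cite{bwn}.

\begin{thm}[Han--Li \cite{hanli}]\label{HL}
Equation \eqref{MA} has a weak solution iff $(M,\xi)$ is weighted K-stable. The current $\omega_\varphi$ is then unique up to automorphisms preserving $\xi$.
\end{thm}

Proposition \ref{bound} requires solutions that are smooth on the whole orbifold. These are provided by our next result, which is proved in Appendix \ref{regularity}.

\begin{prop}\label{smooth}
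Every weak solution of \eqref{MA} is a smooth K\"ahler potential on the orbifold $M$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $\xi$ is the characteristic field of an Einstein metric. Theorem \ref{A} gives a $v$-soliton with the same Killing field, and the biholomorphism $\Phi$ carries it to the given complex structure. Hence $c_1>0$, and Theorem \ref{HL} shows that $(M,\xi)$ is weighted K-stable.

Conversely, if $(M,\xi)$ is weighted K-stable, Theorem \ref{HL} and Proposition \ref{smooth} give a smooth $v$-soliton, and Theorem \ref{A} converts it into the required Einstein metric. The correspondence is bijective and commutes with automorphisms, so uniqueness follows from Theorem \ref{HL}.
\end{proof}

\section{Toric Surfaces}\label{toric}

Now let $\mathbf T$ be two-dimensional, with generators of period $2\pi$. The image of the normalized moment map is the anti-canonical polygon
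$$P=\{p\in\RR^2\mid\langle n_j,p\rangle\geq-1\mbox{ for all }j\},$$
where each $n_j\in\ZZ^2$ is a primitive inward normal multiplied by the ramification index of the corresponding curve. The volume measure pushes forward to $4\pi^2dp$. Thus $\mathcal V$ is the function defined in Theorem \ref{C}.

To find critical points, we examine $\mathcal V$ near infinity. For a unit vector $e$, let $f_e(\tau)$ be the length of the chord $P\cap\{\langle e,p\rangle=\tau\}$, with $f_e=0$ when the chord is empty. Set
$$N(e)=\int_{-\infty}^0f_e\,d\tau,\qquad I(e)=\int_0^\infty\frac{f_e(\tau)-f_e(0)}{\tau^{3/2}}\,d\tau .$$
So $N(e)$ is the area of the part of $P$ where $\langle e,p\rangle<0$. The second integral converges, because $f_e$ is bounded, and is Lipschitz near $0$.

\begin{lem}\label{infinity}
If $I(e)<0$ for some direction $e$ that minimizes $N$, then $\mathcal V$ attains its minimum.
\end{lem}

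\begin{proof}
Let $F=3\mathcal V/4\pi^2$. Since $\sigma$ decreases from $1$ to $0$, we have $F(te)\to N(e)$ as $t\to\infty$, uniformly in $e$. It is therefore enough to find a point where $F<\min N$.

Let $\sigma_0$ equal $\sigma$ for $\ell>0$, and $\sigma-1$ for $\ell<0$. Since $\sigma\,d\ell=d(-1/x)$ and $(\sigma-1)\,d\ell=d(-x^2)$, the integral of $\sigma_0$ over $\RR$ vanishes. Hence
$$F(te)-N(e)=\int_\RR\sigma_0(t\tau)\big(f_e(\tau)-f_e(0)\big)\,d\tau .$$
The function $|\ell|^{3/2}\sigma_0(\ell)$ is bounded. It tends to $1/2$ as $\ell\to+\infty$, and to $0$ as $\ell\to-\infty$. By dominated convergence,
$$\lim_{t\to\infty}t^{3/2}\big(F(te)-N(e)\big)=\tfrac12I(e),$$
and the claim follows.
\end{proof}

\begin{lem}\label{quarter}
If $N(e)>|P|/4$, then $I(e)<0$.
\end{lem}

\begin{proof}
The function $f=f_e$ is concave on its support, so there it satisfies $f\leq f(0)+b\tau$ for some $b$. If $b\leq0$, the claim is immediate. Otherwise, rescale $\tau$ and $f$ so that $f(0)=b=1$. Then $\int_{-\infty}^0f\leq1/2$, and the hypothesis gives $\int_0^\infty f<3/2$.

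Let $f_*$ equal $1+\tau$ on $[0,1]$, and $0$ on $(1,\infty)$. Then
$$\int_0^\infty f_*\,d\tau=\frac32,\qquad \int_0^\infty\tau^{-3/2}(f_*-1)\,d\tau=0 .$$
Moreover, $(\tau^{-3/2}-1)(f-f_*)\leq0$ for all $\tau>0$. Therefore
$$\int_0^\infty\tau^{-3/2}(f-1)\,d\tau=\int_0^\infty\tau^{-3/2}(f-f_*)\,d\tau\leq\int_0^\infty(f-f_*)\,d\tau<0 .\qedhere$$
\end{proof}

Sharpness will come from the following obstruction, which is the triangle inequality familiar from Derdzi\'nski's examples \cite{derd}.

\begin{lem}\label{triangle}
Suppose that $P$ is a triangle, in which the origin has barycentric coordinates $a_1,a_2,a_3$. If some $a_j\geq1/2$, then $M$ has no $\mathbf T$-invariant, conformally K\"ahler metric with $r=3h$.
\end{lem}

\begin{proof}
Such a metric would give a toric K\"ahler metric whose scalar curvature $s$ is a positive affine function on its moment polygon. After rescaling and translation, that polygon is $P$. For affine $f$, Donaldson's formula \cite{dontor,lebtoric} states that
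$$\int_Psf\,dp=2\int_{\partial P}f\,d\varsigma,$$
where $d\varsigma$ is uniform on each edge, and here gives mass $2a_j|P|$ to the edge opposite the $j^{\rm th}$ vertex. Let $s_j$ be the value of $s$ at that vertex. Taking $f$ to be the $j^{\rm th}$ barycentric coordinate gives
$$s_j+(s_1+s_2+s_3)=24(1-a_j).$$
Hence $s_j=12(1-2a_j)$, and positivity requires every $a_j<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By \eqref{futaki}, $\xi$ is a critical point of $\mathcal V$ iff the origin is the barycenter of the measure $v(\langle\xi,p\rangle)\,dp$ on $P$. Berman and Berndtsson \cite[Theorem 1.1]{bb} show that this is exactly the condition for
$$v\big(\langle\xi,\nabla\Psi\rangle\big)\det\nabla^2\Psi=e^{-2\Psi}$$
to have a smooth convex solution $\Psi$ on $\RR^2$ whose gradient maps onto the interior of $P$. Moreover, $\Psi$ then differs from the support function of $P$ by a bounded amount. In logarithmic coordinates on the open orbit, this says that \eqref{MA} has a $\mathbf T$-invariant weak solution. Proposition \ref{smooth} and Theorem \ref{A} now give a $\mathbf T$-invariant Einstein metric, and Proposition \ref{vol} gives its volume. Notice that this existence argument does not use Theorem \ref{HL}.

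Conversely, since maximal tori are conjugate, the characteristic field of any solution can be moved into $\mathfrak t$ by an automorphism. By Theorem \ref{B}, it is then a critical point of $\mathcal V$, and the solution agrees with the one just constructed up to an automorphism.

The area criterion follows from Lemmas \ref{infinity} and \ref{quarter}. Finally, the weighted projective plane with weights $(1,1,2)$ has a triangle of area $4$ as its polygon, with vertices $(0,-1)$ and $(\pm2,1)$. This triangle contains the square with vertices $(\pm1,0)$ and $(0,\pm1)$. Every line through the origin therefore leaves at least a quarter of the area on each side. But the origin has barycentric coordinates $(\frac12,\frac14,\frac14)$, so Lemma \ref{triangle} shows that $\mathcal V$ has no critical point.
\end{proof}

Gr\"unbaum's inequality \cite{grun} says that a line through the barycenter of a planar convex body leaves at least $4/9$ of the area on each side. The K\"ahler--Einstein case, in which the barycenter is the origin, thus lies well inside the range covered by Theorem \ref{C}.

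\begin{cor}
For every $b\geq1$, there are compact toric orbifold surfaces with $b_2=b$ which carry non-K\"ahler, conformally K\"ahler, Einstein metrics.
\end{cor}

\begin{proof}
Take any convex polygon with $b+2$ rational vertices. Place the origin at a rational point close to the barycenter, but different from it. After a rescaling, the normals $n_j$ become integral, and the polygon is the anti-canonical polygon of a toric orbifold with $c_1>0$. By Gr\"unbaum's inequality and Theorem \ref{C}, $\mathcal V$ has a critical point $\xi$. By \eqref{futaki}, $\xi\neq0$.
\end{proof}

\begin{cor}
Exactly thirteen of the sixteen Gorenstein toric del Pezzo surfaces carry conformally K\"ahler, Einstein orbifold metrics.
\end{cor}

\begin{proof}
We inspect the sixteen reflexive polygons, which are displayed in \cite{prv}. Five are triangles. Two of these have barycenter $0$, and the other three are excluded by Lemma \ref{triangle}. Nine of the remaining eleven contain an origin-symmetric polygon with more than half of their area. The last two have area at most $5/2$, and contain a triangle of area $3/2$ with barycenter $0$. Since $\frac49\cdot\frac32>\frac14\cdot\frac52$, all eleven satisfy the area criterion.
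\end{proof}

\section{The Two-Point Blow-Up of $\CP_2$}

The anti-canonical polygon of $\CP_2\#2\overline{\CP}_2$ is the pentagon
$$P=\{p\in[-1,1]^2\mid p_1+p_2\geq-1\},$$
obtained by removing a corner of area $1/2$ from a square of area $4$. Any line through the origin bisects the square, and so leaves area at least $3/2$ on each side. Since $|P|/4=7/8$, Theorem \ref{C} recovers the existence theorem of \cite{clw}.

We can also compute the K\"ahler class, which provides a check on our constants. Take $\xi=(t,t)$; by symmetry, a critical point of $\mathcal V$ along this line is a critical point in the plane. The function $\tau=p_1+p_2$ pushes $dp$ forward to $(2-|\tau|)\,d\tau$ on $[-1,2]$. Using $dk/d\ell=-2\ell v$ and integrating by parts, we find that $t\neq0$ is critical iff
$$x(-t)+x(2t)-2=t\,k(-t).$$
This equation has a root at $t\approx0.66$. By \eqref{areas}, the curve over the edge $\tau=-1$ has area $2\pi k(-t)$, while each adjacent curve has area $2\pi(1-x(-t))/t$. The ratio of the second area to the first is the parameter called $\alpha$ in \cite{lebtoric}, and we obtain
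$$\alpha=\frac{1-x(-t)}{t\,k(-t)}\approx1.044 .$$
This agrees with the critical point $1/\alpha\approx0.958$ of the virtual action \cite{clw,lebhem}.

\section{A Non-Toric Example}

Let $L\subset\CP_2$ be a line, and let $o$ be a point not on it. Blow up $o$ and three distinct points of $L$, and then contract the proper transform of $L$, which is a $(-2)$-curve. The result is a quintic del Pezzo orbifold $M$ with a single $A_1$ point. The identity component of its automorphism group is the $\CC^\times$ of dilations about $o$.

\begin{prop}
This orbifold carries a non-K\"ahler, conformally K\"ahler, Einstein metric whose isometry group is one-dimensional.
\end{prop}

\begin{proof}
We check stability as Ilten and S\"u\ss\ \cite{ilten} do in the unweighted case. Use affine coordinates centered at $o$, with $L$ at infinity, and let $\tau_+=\max(\tau,0)$. The sections of $K_M^{-m}$ of weight $m\tau$, where $-1\leq\tau\leq1$, are the homogeneous polynomials of degree $m(2+\tau)$ which vanish to order $m\tau_+$ along the three lines joining $o$ to the other blown-up points. They form a space of dimension $mf(\tau)+1$, where
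$$f(\tau)=2+\tau-3\tau_+ .$$
Up to a positive factor, $\mathcal V$ is therefore
$$F(t)=\int_{-1}^1\sigma(t\tau)f(\tau)\,d\tau .$$
We have $F(0)=5/6$, while $F$ tends to $3/2$ and $1$ as $t\to+\infty$ and $t\to-\infty$, respectively. So $F$ attains its minimum. Since $\int\tau f\,d\tau=-1/3$, it does so at some $t\neq0$. The corresponding $\xi$ satisfies (i).

Every invariant divisorial valuation is a twist either of the trivial valuation, or of a multiple of $\mathrm{ord}_D$, where $D$ is the proper transform of a line through $o$. We have $\ld(\mathrm{ord}_D)=1$. Let $\epsilon=1$ if $D$ is one of the three special lines, and $\epsilon=0$ otherwise. On the sections of weight $m\tau$, the values of $\mathrm{ord}_D/m$ are evenly spaced from $\epsilon\tau_+$ to $\epsilon\tau_++f(\tau)$. Thus $S_v(\mathrm{ord}_D)$ is the average of $\epsilon\tau_++f/2$ with respect to $v(t\tau)f(\tau)\,d\tau$.

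Now $\tau_++f/2\leq1$, with strict inequality for $\tau<0$. Both possible values of $S_v(\mathrm{ord}_D)$ are therefore less than $1$, and (ii) holds. Theorem \ref{B} provides the metric $h$. Since $s>0$, the self-dual Weyl curvature of $h$ determines $g$ and $\pm J$. Every Killing field of $h$ is thus holomorphic, and hence a multiple of $\xi$.
\end{proof}

\appendix

\section{Orbifold Regularity}\label{regularity}

Here we prove Proposition \ref{smooth}. As in Li and Tian's treatment \cite{litian} of the K\"ahler--Einstein case, we approximate the weak solution by solutions of smooth auxiliary equations. All functions below are $\xi$-invariant, and all local arguments take place in uniformizing charts.

Set $Y=-J\xi$, so that $\ell_\psi=\ell_0+Y\psi$. For a smooth K\"ahler potential $\psi$, the function $\ell_\psi$ takes its values in the fixed interval $\ell_0(M)$. The same is true of a weak solution, wherever it is smooth. Indeed, $\ell_\psi$ is non-decreasing along the flow lines of $Y$, so a value outside this interval would force $\psi$ to be unbounded.

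\begin{lem}\label{aux}
For every smooth $f$, the equation
$$v(\ell_\psi)\,\omega_\psi^2=e^{\psi-f}\,\Omega$$
has a smooth K\"ahler solution. It satisfies $|\psi|\leq C$ and $C^{-1}\omega_0\leq\omega_\psi\leq C\omega_0$, where $C$ depends on $f$ only through $\sup|f|$ and a lower bound for $dd^cf$. If $\|f\|_{C^1}$ is also controlled, then so is $\|\psi\|_{C^{2,\alpha}}$, for some $\alpha>0$.
\end{lem}

\begin{proof}
For $t\in[0,1]$, consider
$$v(\ell_\psi)^t\,\omega_\psi^2=e^{\psi-f_t}\,\Omega,\qquad f_t=tf+(1-t)\log(\Omega/\omega_0^2).$$
At $t=0$, this is solved by $\psi=0$. The linearization is $\mathcal L-1$, where $\mathcal L=\Delta_\psi+t(\log v)'\,Y$. This is invertible on invariant H\"older functions by the maximum principle. The maximum principle also bounds $|\psi|$, so it remains to estimate derivatives.

Let $U=\tr_{\omega_\psi}\omega_0$. The Chern--Lu inequality \cite{lu} gives
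$$\Delta_\psi\log U\geq2U^{-1}\langle\rho_\psi,\omega_0\rangle-CU,$$
where the inner product is that of $\omega_\psi$. By our equation,
$$2\rho_\psi=3\omega_0-\omega_\psi+dd^cf_t+t(\log v)'\,dd^c\ell_\psi+t(\log v)''\,d\ell_\psi\wedge d^c\ell_\psi .$$
Since $dd^c\ell_\psi$ is the Lie derivative of $\omega_\psi$ along $Y$, we have
$$\langle dd^c\ell_\psi,\omega_0\rangle=-YU+\tr_{\omega_\psi}dd^c\ell_0,\qquad
\langle d\ell_\psi\wedge d^c\ell_\psi,\omega_0\rangle=|\xi|_{\omega_0}^2 .$$
Hence $\mathcal L\log U\geq-C(U+1+U^{-1})$. On the other hand, $Y\psi$ is bounded, so $\mathcal L\psi\leq C-U$. Evaluating at a maximum of $\log U-C'\psi$, for $C'$ large, therefore bounds $U$. Since $\omega_\psi^2/\omega_0^2$ is bounded, $\omega_\psi$ is uniformly equivalent to $\omega_0$.

It follows that $\psi$ is bounded in $C^{1,\beta}$ for every $\beta<1$, and so $\omega_\psi^2/\omega_0^2$ is bounded in $C^\beta$. Wang's estimate \cite{yuwang} for complex Monge--Amp\`ere equations with bounded Laplacian and positive H\"older right-hand side now gives a $C^{2,\alpha}$ bound. Schauder theory supplies the higher estimates, and the continuity method completes the proof.
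\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Let $\varphi$ be a weak solution, smooth outside $Z$. An embedding of the underlying variety by a power of $K_M^{-1}$ induces a multiple of the Fubini--Study form, which differs from $\omega_0$ by $dd^c$ of a smooth function on the orbifold. By \cite{cgz}, $\varphi$ is therefore a decreasing limit of smooth $\omega_0$-plurisubharmonic functions $\varphi_j$. These are uniformly bounded, and we may average them to make them invariant.

Apply Lemma \ref{aux} with $f=3\varphi_j$. A subsequence of the solutions converges, in $C^1$ and weakly in every $W^{2,a}$ with $a<\infty$, to a function $\psi$. This limit satisfies $C^{-1}\omega_0\leq\omega_\psi\leq C\omega_0$ and
\begin{equation}\label{frozen}
v(\ell_\psi)\,\omega_\psi^2=e^{\psi-3\varphi}\,\Omega
\end{equation}
almost everywhere. Outside $Z$, the function $\varphi$ also solves \eqref{frozen}. We claim that $\psi=\varphi$.

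Choose a non-zero eigensection $e$ of some $K_M^{-m}$ which vanishes on $Z$, and let $b=m^{-1}\log|e|$, using the norm defined by $\Omega$. Where $e\neq0$, we have $\omega_b=0$, and $\ell_b$ is constant. Let $(\psi_1,\psi_2)$ be either ordering of $(\varphi,\psi)$. For small $\varepsilon>0$, the function
$$(1-\varepsilon)\psi_1+\varepsilon b-\psi_2$$
attains its maximum at a point where $e\neq0$. At that point, $\ell_{\psi_2}=\ell_{\psi_1}+O(\varepsilon)$. By Bony's maximum principle \cite{bony}, the point is also a limit of points at which \eqref{frozen} holds and $\omega_{\psi_2}\geq(1-\varepsilon)\omega_{\psi_1}-o(1)$. So \eqref{frozen} gives $\psi_1-\psi_2\leq O(\varepsilon)$ there. Since $b$ is bounded above, the maximum value is at most $O(\varepsilon)$. Letting $\varepsilon\to0$ shows that $\psi_1\leq\psi_2$, and the claim follows.

In particular, $\varphi$ is $C^1$, and $dd^c\varphi$ is bounded. We may therefore choose the $\varphi_j$ afresh, by mollifying in charts and averaging, so that they are bounded in $C^1$ and have uniformly bounded $dd^c\varphi_j$. Repeating the argument, and using the last assertion of Lemma \ref{aux}, we find that $\varphi\in C^{2,\alpha}$. Schauder theory applied to \eqref{MA} now shows that $\varphi$ is smooth.
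\end{proof}

\end{document}
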